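\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spt}{spt}
\newcommand{\E}{\mathcal E}
\newcommand{\kk}{\mathfrak k}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Closed geodesic nets]{Closed geodesic nets in complete manifolds with sublinear volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complete Riemannian manifold with sublinear volume growth contains a closed stationary geodesic net. This settles the version for nets of Bangert's question on closed geodesics in manifolds of finite volume, with no assumption on the ends. In fact every geodesic segment is a limit of edges of such nets, and when the volume is finite there is an equidistributed sequence of nets. The metric is not assumed to be generic. The main tool is the existence of large bounded regions with mean-concave boundary, combined with the recurrence of the geodesic flow.
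\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper $(M^n,g)$, $n\geq2$, is a connected complete Riemannian manifold without boundary. It has {\it sublinear volume growth} if
$$\liminf_{r\to+\infty}\frac{\vol_g(B_r(p))}{r}=0$$
for one, and hence every, point $p$. Closed manifolds and manifolds of finite volume are examples. By the theorem of Calabi and Yau \cite{Calabi,Yau76}, a non-compact manifold of this kind cannot have nonnegative Ricci curvature. Zhu \cite{Zhu24} proved a version for scalar curvature by means of a statement in which no curvature appears: sublinear growth produces arbitrarily large bounded regions with mean-concave boundary. He contrasted this with the theorems of Chambers--Liokumovich \cite{CL} and Song \cite{Song}, which produce a minimal hypersurface but allow it to be non-compact.

This leaves a basic question. Does slow volume growth alone force the existence of a {\it compact} stationary object? Its oldest form is Bangert's question \cite{Bangert}, see also \cite{BM}, whether every complete manifold of finite volume contains a closed geodesic. The answer is positive for surfaces \cite{Thorbergsson,Bangert}. In higher dimensions the known results need additional hypotheses, as in \cite{BG}.

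The one-dimensional counterparts of minimal varieties with singularities are geodesic nets. A {\it closed geodesic net} is a finite non-empty collection of non-constant geodesic segments, called edges, with positive integer multiplicities, such that at each point the unit tangent vectors of the edges issuing from that point add up to zero, counted with multiplicity. It is a compactly supported stationary integral $1$-varifold. Chambers, Liokumovich, Nabutovsky and Rotman \cite{CLNR} found closed nets in non-compact manifolds whose ends are locally convex. As far as we know, the existence of a single closed net in an arbitrary complete manifold of finite volume was open for $n\geq3$. Our main theorem is the following.

\begin{theorem}\label{Thm: main}
If $(M^n,g)$ has sublinear volume growth, then it contains a closed geodesic net. More precisely, for every non-constant geodesic segment $\gamma:[0,1]\to M$ there is a sequence of closed geodesic nets with edges $\gamma_i$ converging smoothly to $\gamma$. In particular there are infinitely many closed geodesic nets, and their union is dense.
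\end{theorem}

This can be read as a Calabi--Yau theorem without curvature: if some non-empty open set meets no closed geodesic net, then the volume grows at least linearly. The threshold is sharp, since there are manifolds of linear growth with no closed net at all (Appendix \ref{sec: example}).

For finite volume the nets can be made to equidistribute. Let $SM$ be the unit tangent bundle and $\mu$ its Liouville measure.

\begin{theorem}\label{Thm: equi}
Suppose that $(M^n,g)$ has finite volume, and normalize $\mu$ to be a probability measure. There is a sequence of closed geodesic nets $N_i$, with edges $\gamma$ parametrized by arc length, multiplicities $m_\gamma$ and total length $L_i=\sum m_\gamma\,\mathrm{length}(\gamma)$, such that
$$\lim_{i\to\infty}\frac1{L_i}\sum_{\gamma\in N_i}m_\gamma\int f(\gamma'(s))\dd s=\int_{SM}f\dd\mu$$
for every bounded continuous function $f$ on $SM$ with $f(-\xi)=f(\xi)$.
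\end{theorem}

On closed manifolds, density of geodesic nets was proved for generic metrics by Liokumovich and Staffa \cite{LS}. Equidistribution in $M$ for generic metrics was derived from the Weyl law for $1$-cycles by Li and Staffa \cite{LiS}. Theorems \ref{Thm: main} and \ref{Thm: equi} hold for every metric, so they appear to be new in the closed case as well.

We do not use min-max theory. Compactness comes instead from the following form of Zhu's lemma \cite[Lemma 1.2]{Zhu24}, which was also found by Lott \cite{Lott} and was extended to all dimensions by Bi and Zhu \cite{BZ}. We need only the consequence of mean-concavity stated in (ii), and we include a proof by the same $\mu$-bubble argument.

\begin{lemma}\label{Lem: concave}
Let $(M^n,g)$ have sublinear volume growth. Every compact set lies in a bounded connected open set $\Omega$ whose closure $K$ has the following properties.
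\begin{itemize}
\item[(i)] $\vol(K\setminus\Omega)=0$, and there is $c>0$ such that $\vol(K\cap B_r(x))\geq cr^n$ for $x\in K$ and $0<r\leq1$.
\item[(ii)] For every $x\in K$ and every non-zero $w\in T_xM$, there are points $y\in\Omega$ arbitrarily close to $x$ with $\ip{\exp_x^{-1}y}{w}>0$.
\end{itemize}
\end{lemma}

Property (ii) says that every point of $K$, including those on its boundary, can be pulled in any direction by geodesics ending in $K$. We use it to build a continuum of geodesic segments whose tensions cancel, and then replace this continuum by a finite net.

To state the result of this construction we fix some notation. A non-zero vector $e=(x,v)\in TM$ defines the segment $\gamma_e(t)=\exp_x(tv)$, $t\in[0,1]$. We write
$$y=\gamma_e(1),\qquad \ell(e)=|v|,\qquad u=u(e)=\frac v{|v|},\qquad \bar e=(y,-\gamma_e'(1)),\qquad \bar u=u(\bar e).$$
Let $\E$ be the open set of those $e$ for which $y$ is not conjugate to $x$ along $\gamma_e$. The map $e\mapsto(x,y)$ is a local diffeomorphism from $\E$ to $M\times M$. So $\ell$ is locally a smooth function of $(x,y)$, with $\nabla_x\ell=-u$ and $\nabla_y\ell=-\bar u$. The pull-back of $\mathrm dx\dd y$ to $\E$ is denoted by $\mathrm de$.

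Given $K$, let $\E_K\subset\E$ consist of the segments with both endpoints in $K$. For $x\in M$, let $\E_x\subset\E$ consist of the segments that start at $x$ and end in $K$. A {\it density} is a function $\sigma\in C_c^\infty(\E)$ with $\sigma(\bar e)=\sigma(e)$. Its {\it force} is the smooth vector field
$$F_\sigma(x)=\int_{\E_x}\sigma u\dd y,$$
and $\sigma$ is {\it balanced} if $F_\sigma=0$ on $K$. Integrals in $\mathrm de$ and inequalities between densities always refer to $\E_K$. A {\it net measure} is a positive multiple of $\sum m_e(\delta_e+\delta_{\bar e})$, where the segments $\gamma_e$ with multiplicities $m_e$ form a closed geodesic net.

\begin{proposition}\label{Prop: closing}
Let $(M^n,g)$ have sublinear volume growth. Every compact set lies in the interior of a compact set $K$ for which there is a constant $C$ with the following property. For every density $\sigma\geq0$ and every $\eta>0$ there is a density $\omega\geq\sigma$ such that
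\begin{equation}\label{Eq: cost}
\int(\omega-\sigma)\,\ell\dd e<C\|F_\sigma\|_{L^2(K)}+\eta,
\end{equation}
and the measure $\omega\dd e$ on $\E_K$ is a weak limit of net measures supported in a fixed compact subset of $\E$.
\end{proposition}

Two ideas in the proof have classical sources. The duality between positive tensions and motions that shorten no edge is standard for finite tensegrity frameworks \cite{RW}. Excluding such motions by recurrence is modelled on the fact that manifolds of finite volume carry no non-constant convex function \cite{Yau74}.

Our nets have vertices and multiplicities, and the proof gives no bound on their length. Bangert's question for smooth closed geodesics is not answered here. Neither is the corresponding question for hypersurfaces.

\begin{question}
Does every complete manifold with sublinear volume growth and dimension $3\leq n\leq7$ contain a closed embedded minimal hypersurface?
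\end{question}

\section{The proof}

Assume from now on that $M$ has sublinear volume growth. Let $\rho$ be a smooth proper function with $|\nabla\rho|\leq2$ and $|\rho-\dist(p,\cdot)|\leq1$. For large $r$, the co-area formula gives a regular value $t\in[r/4,r/2]$ of $\rho$ whose level set has area at most $8\vol(B_r(p))/r$. Hence $M$ is exhausted by bounded smooth open sets $\Omega_i$ with
\begin{equation}\label{Eq: thin}
\overline\Omega_i\subset\Omega_{i+1},\qquad\mathcal H^{n-1}(\partial\Omega_i)\to0.
\end{equation}
If $M$ is compact, we take $\Omega_i=M$.

\begin{proof}[Proof of Lemma \ref{Lem: concave}]
If $M$ is compact, take $\Omega=M$. Otherwise we may assume that the given compact set $K_0$ is connected and contains a closed ball $B_0$. Choose a connected smooth compact domain $K_1$ with $K_0$ in its interior. For large $i$, choose a smooth function $h:\Omega_{i+1}\to(0,+\infty)$ such that $h\leq1$ on $K_1$, $\int_{\Omega_i}h\leq1/i$, and $h\to+\infty$ at $\partial\Omega_{i+1}$. Minimize
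$$\mathcal A(E)=P(E)+\int_Eh$$
among Caccioppoli sets with $B_0\subset E\Subset\Omega_{i+1}$, where $P$ is the perimeter. The hypersurfaces parallel and close to $\partial\Omega_{i+1}$ have bounded mean curvature and serve as barriers, so a minimizer $E$ exists (see \cite[Proposition 2.1]{Zhu21}). Comparison with $\Omega_i$ shows that $P(E)\to0$ as $i\to\infty$. Since $E\supset B_0$, the relative isoperimetric inequality in $K_1$ gives $\vol(K_1\setminus E)\to0$.

For $x$ near $K_0$ and small $r$ put $v(r)=\vol(B_r(x)\setminus E)$. Comparing $E$ with $E\cup B_r(x)$ and using the isoperimetric inequality gives $cv^{(n-1)/n}\leq2v'+v$. So either $v$ vanishes for small $r$, or $v(r)\geq cr^n$ for $r\leq r_0$, with $c$ and $r_0$ independent of $i$. The second alternative is impossible for large $i$. Thus $E$ contains a neighborhood of $K_0$ up to a null set, and the obstacle $B_0$ is not touched.

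We now apply the regularity theory for local minimizers of $\mathcal A$ \cite{Maggi,Morgan}. The set $E$ has an open representative $\Omega$ satisfying (i). Its boundary is smooth outside a closed set of dimension at most $n-8$, with mean curvature $-h<0$ for the outer normal. A boundary point at which $\Omega$ lies locally on one side of a smooth hypersurface is regular, because its tangent cones lie in a half-space. Finally $\Omega$ is connected, since discarding the components that do not contain $K_0$ would decrease $\mathcal A$.

Property (ii) is clear for $x\in\Omega$. If it fails at $x\in\partial\Omega$, then near $x$ the set $\Omega$ lies on one side of $\exp_x(w^\perp)$. So $x$ is regular. The second fundamental form of $\exp_x(w^\perp)$ vanishes at $x$, hence the mean curvature of $\partial\Omega$ at $x$ is nonnegative. This is a contradiction.
\end{proof}

We now choose the set $K$ of Proposition \ref{Prop: closing}. A vector field is {\it homothetic} if $\mathcal L_Xg=2\lambda g$ for a constant $\lambda$. On a connected open set such a field is determined by its $1$-jet at one point. Along an exhaustion of $M$ by bounded connected open sets, the dimension of the space of homothetic fields is therefore finite and non-increasing, so it is eventually constant. We apply Lemma \ref{Lem: concave} to a compact set that contains both the given one and a member of the exhaustion at which the dimension has stabilized. Then
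\begin{equation}\label{Eq: extension}
\mbox{every homothetic field on $\Omega$ extends to a homothetic field on $M$.}
\end{equation}
The sets $\Omega$ and $K=\overline\Omega$ are fixed until the end of the proof of Proposition \ref{Prop: closing}, and constants may depend on them.

Let $L^2$ be the space of square integrable vector fields on $K$, and let $\kk\subset L^2$ consist of the restrictions of the Killing fields of $M$. A field on $K$ is called smooth if it extends smoothly to $M$. The {\it strain} of $X\in L^2$ is the first variation of length,
$$sX(e)=-\ip{X(x)}{u}-\ip{X(y)}{\bar u},\qquad e\in\E_K.$$
For every density $\sigma$ we have
\begin{equation}\label{Eq: duality}
\int\sigma\,sX\dd e=-2\int_K\ip{F_\sigma}{X}\dd x.
\end{equation}
If $X$ is homothetic on $M$, then $sX=\lambda\ell$. In particular $s$ vanishes on $\kk$, and every force $F_\sigma$ is orthogonal to $\kk$.

\begin{lemma}\label{Lem: recurrence}
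If $X\in L^2$ and $sX\geq0$ almost everywhere on $\E_K$, then $X\in\kk$.
\end{lemma}

\begin{proof}
Let $G_t$ be the geodesic flow on $SM$, and fix $\tau>0$. We first show that a Borel set $W\subset SM$ is null if the sets $G_{k\tau}W$, $k\in\mathbb Z$, are pairwise disjoint. We may assume that $W\subset S\Omega_i$ for all large $i$. As $S\Omega_i$ has finite measure, almost every $\xi\in W$ has a least $k\geq0$ with $G_{(k+1)\tau}\xi\notin S\Omega_i$. The map $\xi\mapsto G_{k\tau}\xi$ is injective and preserves measure. Its image consists of vectors whose geodesics meet $\partial\Omega_i$ within time $\tau$. Hence $\mu(W)\leq C(n)\,\tau\,\mathcal H^{n-1}(\partial\Omega_i)$, with $\mu$ unnormalized, and this tends to zero by \eqref{Eq: thin}. Applying this to $W=G_{-\tau}R\setminus R$, we obtain
\begin{equation}\label{Eq: conservative}
\mu(G_{-\tau}R\setminus R)=0\quad\mbox{whenever $G_tR\subset R$ for all $t\geq0$.}
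\end{equation}

Parametrize segments by their initial direction $\xi\in SM$ and their length $t$. Conjugate points are isolated along each geodesic, so $\E$ has full measure for $\mathrm d\mu\dd t$. On $\E$ this measure has the same null sets as $\mathrm de$. Put $f(\xi)=\ip{X}{\xi}$ on $SK$, so that $sX=f(G_t\xi)-f(\xi)$. For a rational number $a$, let
$$A=\{\xi\in SK:f(\xi)>a\},\qquad A'=SK\setminus A.$$
Let $R$ be the set of $\xi\in SM$ for which $\{t<0:G_t\xi\in A\}$ has positive measure. It is invariant under the forward flow. By the Lebesgue density theorem along orbits, $A\setminus R$ is null. Since $sX\geq0$, the set $A'\cap R$ is null. By \eqref{Eq: conservative}, $A'\cap G_{-t}A$ is then null for every $t>0$. As $a$ is arbitrary, $sX\leq0$ almost everywhere, and so $sX=0$ almost everywhere.

Near a given point of $\Omega$, choose a density $\sigma\geq0$ for which $\int_{\E_x}\sigma\,u\otimes u\dd y$ is invertible. The equation $sX=0$ gives
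$$\Big(\int_{\E_x}\sigma\,u\otimes u\dd y\Big)X(x)=-\int_{\E_x}\sigma\,u\,\ip{\bar u}{X(y)}\dd y.$$
The right side is smooth in $x$, so $X$ is smooth in $\Omega$. The vanishing of $sX$ on short segments shows that $X$ is a Killing field on $\Omega$. By \eqref{Eq: extension}, $X\in\kk$.
\end{proof}

The next lemma makes this quantitative, using only a compact family of segments. We write $a_\pm=\max\{\pm a,0\}$.

\begin{lemma}\label{Lem: coercive}
There are a density $\omega_*\geq0$ and a constant $c>0$ such that
\begin{align}
\int_{\E_x}\omega_*\ip uw_+^2\dd y&\geq c|w|^2&&\mbox{for $x$ near $K$ and $w\in T_xM$,}\label{Eq: surround}\\
\int\omega_*\,(sX)_-^2\dd e&\geq c\|X\|_{L^2}^2&&\mbox{for $X\in\kk^\perp$.}\label{Eq: coercive}
\end{align}
\end{lemma}

\begin{proof}
Choose an increasing sequence of densities $0\leq\omega_j\leq1$ such that, on each compact subset of $\E$, we have $\omega_j=1$ for large $j$. By Lemma \ref{Lem: concave}(ii) and the compactness of $SK$, some $\omega_j$ satisfies \eqref{Eq: surround}. We may assume that $\omega_1$ does, and then all of them do.

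Let $X\in L^2$ and $w=X(x)/|X(x)|$. We have $\ip{X(x)}u\leq(sX)_--\ip{X(y)}{\bar u}$. Multiply by $\omega_1\ip uw_+$ and integrate over $\E_x$. For almost every $x\in K$ this gives
\begin{equation}\label{Eq: pointwise}
c|X(x)|\leq\int_{\E_x}\omega_1(sX)_-\dd y+T(X),
\end{equation}
where
$$T(X)=\sup_{(x,w)\in SK}\Big|\int_{\E_x}\omega_1\ip uw_+\ip{X(y)}{\bar u}\dd y\Big|.$$
The linear functionals in this supremum form a compact subset of the dual of $L^2$. So $T(X_j)\to0$ whenever $X_j\to0$ weakly.

Suppose that no $\omega_j$ satisfies \eqref{Eq: coercive}. Then there are $X_j\in\kk^\perp$ with $\|X_j\|_{L^2}=1$ and $\int\omega_j(sX_j)_-^2\dd e\to0$. Pass to a subsequence with a weak limit $X\in\kk^\perp$. For each fixed $k$, the functional $\int\omega_k(sX)_-^2\dd e$ is convex and continuous, hence weakly lower semicontinuous. Therefore $sX\geq0$ almost everywhere, and $X=0$ by Lemma \ref{Lem: recurrence}. Now \eqref{Eq: pointwise} gives $\|X_j\|_{L^2}\to0$, a contradiction.
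\end{proof}

We can now cancel the force of any density by adding nonnegative tension.

\begin{lemma}\label{Lem: balance}
There is a constant $C$ with the following property. For every density $\sigma\geq0$ and every $\eta>0$ there is a balanced density $\omega$ which satisfies \eqref{Eq: cost} and $\omega\geq\sigma+c\,\omega_*$ for some $c>0$.
\end{lemma}

\begin{proof}
Let $\psi(a)=\int_a^\infty\log(1+e^{-t})\dd t$. Then
$$0<\psi''<1,\qquad 0<-\psi'(a)\leq1+|a|,\qquad\psi(a)\geq\tfrac12a_-^2.$$
For $\tau>0$ consider the convex functional
$$J(X)=\tau\int\omega_*\,\psi(sX)\dd e-\int\sigma\,sX\dd e$$
on $\kk^\perp$. By \eqref{Eq: duality} and \eqref{Eq: coercive},
$$J(X)\geq\tfrac12c\tau\|X\|_{L^2}^2-2\|F_\sigma\|_{L^2}\|X\|_{L^2},\qquad J(0)\leq C\tau.$$
So $J$ has a minimizer $X$, and $\|X\|_{L^2}\leq C(1+\|F_\sigma\|_{L^2}/\tau)$. Put
$$\omega=\sigma-\tau\,\omega_*\,\psi'(sX).$$
The Euler--Lagrange equation is $\int\omega\,sZ\dd e=0$ for $Z\in\kk^\perp$. This holds trivially for $Z\in\kk$, so $F_\omega=0$ almost everywhere on $K$. Since $\ell$ is bounded on $\spt\omega_*$,
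$$\int(\omega-\sigma)\,\ell\dd e\leq C\tau(1+\|X\|_{L^2})\leq C(\tau+\|F_\sigma\|_{L^2}),$$
which gives \eqref{Eq: cost} for small $\tau$.

It remains to see that $X$ is smooth. The equation $F_\omega(x)=0$ says that $X(x)$ is the minimum point of the strictly convex function
$$\Phi(x,w)=\tau\int_{\E_x}\omega_*\,\psi\big(-\ip wu-\ip{X(y)}{\bar u}\big)\dd y+\ip{F_\sigma(x)}w,\qquad w\in T_xM.$$
By \eqref{Eq: surround} we have $\Phi(x,w)\geq c'|w|^2-C'$ and $\Phi(x,0)\leq C'$, uniformly for $x$ near $K$. Hence $X$ is bounded. It follows that $\Phi$ is smooth, and by \eqref{Eq: surround} its Hessian in $w$ is positive definite. The minimum point therefore depends smoothly on $x$ in a neighborhood of $K$. So $X$ is smooth, $\omega$ is a density, and $-\psi'(sX)$ has a positive lower bound.
\end{proof}

We also need a linear way to cancel forces. Consider the bounded self-adjoint operator
$$BZ(x)=\Big(\int_{\E_x}\omega_*\,u\otimes u\dd y\Big)Z(x)+\int_{\E_x}\omega_*\,u\,\ip{\bar u}{Z(y)}\dd y$$
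on $L^2$. It satisfies $BZ=-F_{\omega_*sZ}$ and $\ip{BZ}Z=\frac12\int\omega_*(sZ)^2\dd e$. By \eqref{Eq: coercive} it is invertible on $\kk^\perp$. For a density $\sigma$ of any sign, put $Z_\sigma=-B^{-1}F_\sigma$. The matrix in the first term of $B$ is invertible by \eqref{Eq: surround}, and the second term is smoothing. Therefore $Z_\sigma$ is smooth, and
\begin{equation}\label{Eq: projection}
\Pi\sigma:=\sigma-\omega_*\,sZ_\sigma\ \mbox{ is a balanced density},\qquad\sup_K|Z_\sigma|\leq C\sup_K|F_\sigma|.
\end{equation}

To pass from a balanced density to a finite net we shall move the endpoints, so we need the second variation of length. Let $q_X(e)$ be the Hessian of $\ell$ on $M\times M$, evaluated on the vector $(X(x),X(y))$. For a density $\sigma$, define a bounded self-adjoint operator on $L^2$ by
$$H_\sigma X(x)=D_\sigma(x)X(x)+\int_{\E_x}\sigma\,(\nabla_y\nabla_x\ell)X(y)\dd y,\qquad D_\sigma(x)=\int_{\E_x}\sigma\,\nabla_x^2\ell\dd y.$$
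Then $\ip{H_\sigma X}X=\frac12\int\sigma\,q_X\dd e$. If $D_\sigma$ is positive definite on $K$, then $H_\sigma$ is Fredholm and its kernel consists of smooth fields. If $\sigma$ is balanced, it stays balanced when all segments are moved by an isometry, and differentiating gives $\kk\subset\ker H_\sigma$. We show that any further kernel can be removed.

\begin{lemma}\label{Lem: homothety}
Let $X$ and $Y$ be smooth fields such that $q_X=sY$ on all segments in $\E$ with both endpoints in $\Omega$. Then $X$ is homothetic on $\Omega$.
\end{lemma}

\begin{proof}
Let $\phi_t(x)=\exp_x(tX-\frac12t^2Y)$, and write
$$g_t=\phi_t^*g=g+tA_1+\tfrac12t^2A_2+O(t^3),\qquad A_1=\mathcal L_Xg.$$
Let $\gamma$ be a short unit speed geodesic in $\Omega$, of length $\ell$, and let $d(t)$ be the $g_t$-distance between its endpoints. By hypothesis $d''(0)=q_X-sY=0$.

On the other hand, $d(t)$ is the minimum of the $g_t$-length among normal graphs over $\gamma$ with the same endpoints. The index form $I$ of $\gamma$ is positive definite, and differentiating the minimum twice gives
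\begin{equation}\label{Eq: second}
0=d''(0)=\int_\gamma\Big(\tfrac12A_2(\gamma',\gamma')-\tfrac14A_1(\gamma',\gamma')^2\Big)\dd s-I(W,W).
\end{equation}
Here $W$ is the normal field vanishing at the endpoints that solves $I(W,\cdot)=-\int_\gamma\ip{R_\gamma}{\cdot}$, and $\int_\gamma\ip{R_\gamma}{\cdot}$ is the first variation at $\gamma$ of the functional $\frac12\int A_1(c',c')/|c'|$ on curves $c$. The normal field $R_\gamma$ is bounded independently of $\ell$, so $I(W,W)=O(\ell^3)$.

Divide \eqref{Eq: second} by $\ell$ and let $\ell\to0$. We obtain $2A_2(v,v)|v|^2=A_1(v,v)^2$ for all tangent vectors $v$. The polynomial $|v|^2$ is irreducible over $\mathbb R$ because $n\geq2$, so it divides $A_1(v,v)$. Thus $A_1=2\lambda g$ for a function $\lambda$.

The integrand in \eqref{Eq: second} vanishes identically, so $W=0$ and $R_\gamma=0$ for every short $\gamma$. The functional above is now $\int\lambda\dd s$, so $R_\gamma$ is the component of $\nabla\lambda$ normal to $\gamma$. Hence $\nabla\lambda=0$, and $\lambda$ is constant on the connected set $\Omega$.
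\end{proof}

\begin{lemma}\label{Lem: nondegenerate}
In Lemma \ref{Lem: balance} we may require in addition that $D_\omega$ is positive definite on $K$ and that $\ker H_\omega=\kk$.
\end{lemma}

\begin{proof}
Let $\mathcal O$ be the set of densities $\omega$ that satisfy the conclusions of Lemma \ref{Lem: balance} and have $D_\omega>0$ on $K$.

We first check that $\mathcal O$ is non-empty. Fix a small $\theta>0$ and a smooth function $\chi:\mathbb R\to[0,1]$ which is supported in $(0,1)$ and equals $1$ on $[\theta,\frac12]$. For small $\delta$ let $\sigma_\delta=\delta^{-n}\chi(\ell/\delta)$, cut off away from $K$. Then $\int_{\E_x}\sigma_\delta\dd y\leq C$, with $C$ independent of $\delta$. On short segments $\nabla_x^2\ell\geq(2\ell)^{-1}(\mathrm{Id}-u\otimes u)$. By Lemma \ref{Lem: concave}(i), the set $K\cap B_{\delta/2}(x)$ still has volume at least $c\delta^n$ after we remove $B_{\theta\delta}(x)$ and a double cone of angle $\theta$ around any given direction. Hence $D_{\sigma_\delta}\geq c\delta^{-1}\mathrm{Id}$ on $K$. By \eqref{Eq: projection},
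$$\Pi\sigma_\delta\geq-C\omega_*,\qquad\int|\Pi\sigma_\delta|\,\ell\dd e\leq C,\qquad D_{\Pi\sigma_\delta}\geq(c\delta^{-1}-C)\,\mathrm{Id},$$
with constants independent of $\delta$. Let $\omega_0$ be given by Lemma \ref{Lem: balance}. Choosing first $t>0$ and then $\delta$ small, we get $\omega_0+t\,\Pi\sigma_\delta\in\mathcal O$.

Now choose $\omega\in\mathcal O$ for which $\mathcal N=\ker H_\omega$ has the least dimension. Let $\beta\geq0$ be any density. Then $\omega+t\,\Pi\beta\in\mathcal O$ for small $t>0$. Let $Q$ be the orthogonal projection onto $\mathcal N$. Since $H_\omega$ is invertible on $\mathcal N^\perp$, the kernel of $H_\omega+tH_{\Pi\beta}$ is isomorphic to the kernel of its Schur complement on $\mathcal N$, which equals $t\,QH_{\Pi\beta}Q+O(t^2)$. By the minimality of $\dim\mathcal N$, the Schur complement is zero, so $QH_{\Pi\beta}Q=0$. For $X\in\mathcal N$ this means
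$$\int\beta\,q_X\dd e=\int\omega_*\,sZ_\beta\,q_X\dd e.$$
Put $Y=Z_{\omega_*q_X}$, which does not depend on $\beta$. Both $\omega_*q_X-\omega_*sY$ and $\beta-\omega_*sZ_\beta$ are balanced, so \eqref{Eq: duality} gives
$$\int\omega_*\,q_X\,sZ_\beta\dd e=\int\omega_*\,sY\,sZ_\beta\dd e=\int\beta\,sY\dd e.$$
Thus $\int\beta(q_X-sY)\dd e=0$ for all densities $\beta\geq0$. The function $q_X-sY$ is continuous and invariant under $e\mapsto\bar e$, so it vanishes on all segments with endpoints in $\Omega$.

By Lemma \ref{Lem: homothety} and \eqref{Eq: extension}, $X$ is the restriction of a homothetic field on $M$. As $\omega$ is balanced,
$$0=\int\omega\,sX\dd e=\lambda\int\omega\,\ell\dd e.$$
Hence $\lambda=0$ and $X\in\kk$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop: closing}]
Let $\omega$ be given by Lemma \ref{Lem: nondegenerate}. We must approximate $\omega\dd e$ by net measures.

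Cover $\spt\omega\cap\E_K$ by finitely many relatively compact open subsets of $\E$, each mapped diffeomorphically by the endpoint map onto an open set $O_\alpha\subset M\times M$. Let $e_\alpha:O_\alpha\to\E$ be the inverse map, and put $\ell_\alpha=\ell\circ e_\alpha$. A partition of unity splits $\omega/2$ into nonnegative continuous functions $\omega_\alpha$ on $K\times K$ with compact support in $O_\alpha$. Fix compact neighborhoods $Q_\alpha\subset O_\alpha$ of these supports.

Let $\mathcal B$ be the Banach space of bounded Borel vector fields on $K$, with the supremum norm. For small $X\in\mathcal B$ put $\phi(x)=\exp_xX(x)$. Let $\omega'=(\omega'_\alpha)$ be bounded Borel functions on $K\times K$ which vanish outside $Q_\alpha$. For $z$ near $x$ define
$$\Lambda_x(z)=\sum_\alpha\int_K\Big(\omega'_\alpha(x,y)\,\ell_\alpha(z,\phi(y))+\omega'_\alpha(y,x)\,\ell_\alpha(\phi(y),z)\Big)\dd y.$$
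We claim that if $\omega'$ is uniformly close to $(\omega_\alpha)$, then there is a small $X\in\mathcal B$ with
\begin{equation}\label{Eq: equilibrium}
\nabla\Lambda_x(\phi(x))=0\qquad\mbox{for all }x\in K,
\end{equation}
and that $X\to0$ as $\omega'\to(\omega_\alpha)$.

Let $\xi_1,\dots,\xi_k$ be a basis of the Killing fields of $M$. For $(X,c)\in\mathcal B\times\mathbb R^k$ consider the system
\begin{equation}\label{Eq: system}
\nabla\Lambda_x(\phi(x))-\sum_jc_j\,\xi_j(\phi(x))=0,\qquad\int_K\ip X{\xi_j}\dd x=0\quad(1\leq j\leq k),
\end{equation}
where the first vector is parallel transported from $\phi(x)$ back to $x$. The left sides depend smoothly on $(X,c)$ and on $\omega'$ in the supremum norms. For $\omega'=(\omega_\alpha)$, the pair $(0,0)$ is a solution because $\omega$ is balanced. The linearization there is
$$(X,c)\mapsto\Big(H_\omega X-\sum_jc_j\xi_j,\ \Big(\int_K\ip X{\xi_j}\dd x\Big)_j\Big).$$
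It is invertible on $L^2\times\mathbb R^k$, since $H_\omega$ is self-adjoint and Fredholm with kernel $\kk$. It is then invertible on $\mathcal B\times\mathbb R^k$, since $D_\omega$ is invertible and the integral part of $H_\omega$ maps $L^2$ boundedly into $\mathcal B$. The implicit function theorem gives a small solution of \eqref{Eq: system}.

Killing fields do not change the length of any geodesic segment, so
$$\int_K\ip{\nabla\Lambda_x(\phi(x))}{\xi_j(\phi(x))}\dd x=0\qquad\mbox{for all }j.$$
The Gram matrix of the fields $\xi_j\circ\phi$ is invertible for small $X$. Hence $c=0$, which proves the claim.

Now partition $K$ into finitely many Borel sets $C_a$ of positive volume and small diameter. Choose $\omega'_\alpha\geq0$ uniformly close to $\omega_\alpha$ and constant on each $C_a\times C_b$, in such a way that the numbers
$$m_{\alpha ab}=\int_{C_a\times C_b}\omega'_\alpha\dd x\dd y$$
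are rational. Let $\phi$ solve \eqref{Eq: equilibrium}. The function $\Lambda_x$ is the same for all $x\in C_a$. Fix a small $r>0$ and points $x_a\in C_a$. When the partition is fine enough and $\omega'$ is close enough to $(\omega_\alpha)$, the Hessian of this function on $B_r(x_a)$ is close to $D_\omega(x_a)$, and $\phi(C_a)\subset B_r(x_a)$. The function is thus strictly convex on that ball and has at most one critical point there. By \eqref{Eq: equilibrium}, $\phi$ is constant on $C_a$, with value $p_a$ say.

For each $m_{\alpha ab}>0$ take the segment $e_{\alpha ab}=e_\alpha(p_a,p_b)$ with weight $m_{\alpha ab}$. Multiplying \eqref{Eq: equilibrium} by $\vol(C_a)$ gives
$$\sum_{\alpha,b}\big(m_{\alpha ab}\,u(e_{\alpha ab})+m_{\alpha ba}\,u(\bar e_{\alpha ba})\big)=0\qquad\mbox{for every }a.$$
After clearing denominators, these segments form a closed geodesic net. As the mesh tends to zero and $\omega'\to(\omega_\alpha)$, the maps $\phi$ converge uniformly to the identity. So the net measures $\sum m_{\alpha ab}(\delta_{e_{\alpha ab}}+\delta_{\bar e_{\alpha ab}})$ are supported in a fixed compact subset of $\E$ and converge weakly to $\omega\dd e$.
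\end{proof}

Both theorems now follow quickly.

\begin{proof}[Proof of Theorem \ref{Thm: main}]
Conjugate points are isolated along a geodesic, so by a diagonal argument we may assume that $\gamma=\gamma_e$ with $e\in\E$. Choose $K$ as in Proposition \ref{Prop: closing} with both endpoints of $\gamma$ in its interior, and choose a density $\sigma\geq0$ with $\sigma(e)>0$. The resulting measure $\omega\dd e$ gives positive mass to every neighborhood of $e$. So the approximating net measures have atoms converging to $e$, and these are the required edges. Their union is dense because $\gamma$ is arbitrary. There are infinitely many nets because each of them has zero volume.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: equi}]
As before, parametrize segments by $(\xi,t)\in SM\times(0,\infty)$. To a measure $\nu$ on the space of segments associate the measure $\hat\nu$ on $SM$ defined by
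$$\int_{SM}f\dd\hat\nu=\int\Big(\int_0^tf(G_s\xi)\dd s\Big)\dd\nu(\xi,t).$$
For the measure $\nu_T=2T^{-2}\dd\mu\dd t$ on $SM\times(0,T)$, the invariance of $\mu$ gives $\hat\nu_T=\mu$.

Fix $\eta>0$, and choose $K$ as in Proposition \ref{Prop: closing} with $\mu(SM\setminus SK)<\eta$. Discarding from $\nu_T$ the segments with an endpoint outside $K$ changes $\hat\nu_T$ by at most $2\eta$ in total variation. On $\E$, the measures $\mathrm d\mu\dd t$ and $\mathrm de$ are smooth, positive and invariant under $e\mapsto\bar e$. Moreover $\E$ has full measure. Multiplying by a symmetric cut-off function, we therefore find a density $\sigma\geq0$ with
$$\sigma\dd e\leq\nu_T,\qquad\|\widehat{\sigma\dd e}-\mu\|\leq3\eta.$$
For $x\in K$ the first inequality gives
$$|F_\sigma(x)|\leq\int_{\E_x}\sigma\dd y\leq\frac2{T\vol(M)}.$$
The constant in \eqref{Eq: cost} depends on $K$ but not on $T$. So for large $T$, Proposition \ref{Prop: closing} yields a density $\omega$ with $\|\widehat{\omega\dd e}-\mu\|\leq5\eta$ such that $\omega\dd e$ is a weak limit of net measures.

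The map $\nu\mapsto\hat\nu$ is weakly continuous on measures supported in a fixed compact set. Letting $\eta\to0$ and taking a diagonal sequence, we obtain net measures $\nu_i$ such that $\hat\nu_i\to\mu$ against bounded continuous functions. On even functions, $\hat\nu_i$ is a constant multiple of integration along the corresponding net $N_i$. The total mass of $\hat\nu_i$ tends to $1$, and the theorem follows.
\end{proof}

\appendix
\section{Manifolds of linear growth without closed nets}\label{sec: example}

\begin{lemma}
For every $n\geq2$ and $\varepsilon>0$ there is a complete metric on $\mathbb R\times S^{n-1}$ with $\vol(B_r(p))\leq\varepsilon r$ for all $r>0$ and all $p$, which contains no closed geodesic net.
\end{lemma}

\begin{proof}
Take $g=\mathrm dt^2+f(t)^2g_{S^{n-1}}$ with $f=a(2+\tanh t)$. A ball of radius $r$ lies in a slab of length $2r$, so the volume bound holds when $a>0$ is small. The field $X=f\,\partial_t$ satisfies $\nabla X=f'\,\mathrm{Id}$. Suppose that the edges $\gamma$, with multiplicities $m_\gamma$, form a closed geodesic net. Summing the balancing conditions paired with $X$ gives
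$$0=\sum_\gamma m_\gamma\int_\gamma\frac{\mathrm d}{\mathrm ds}\ip X{\gamma'}\dd s=\sum_\gamma m_\gamma\int_\gamma f'\dd s>0,$$
which is impossible.
\end{proof}

\end{document}
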